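\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\id}{\mathbf{1}}

\begin{document}

\title[RSW estimates without positive correlations]{Russo-Seymour-Welsh estimates for planar Gaussian fields without positive correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
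The Russo-Seymour-Welsh (RSW) estimate says that the nodal set of a planar Gaussian field crosses a large domain with probability bounded away from zero. Existing proofs require the correlations to be both non-negative and integrable. We show that neither property is needed.

For fields with the symmetries of the square, we prove the estimate whenever the correlation kernel is $O(|x|^{-2-\delta})$ and has non-zero integral, with no condition on its sign. We also prove it for kernels of order $|x|^{-\alpha}$ at infinity, for every $\alpha \in (0,2]$, and for oscillating kernels such as that of the band-limited field with spectrum a disc. In each case all nodal lines and nodal domains are bounded. The main tool is a necessary and sufficient condition for a Gaussian field to satisfy $\Pb(A \cap B) \ge (\Pb(A)\Pb(B))^p$ for all increasing events, which for $p = 1$ is Pitt's theorem. Integrable kernels with zero integral, and the random plane wave, are not covered.
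\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

Consider a stationary Gaussian field $\Psi$ on $\R^2$ with continuous sample paths, mean zero and variance one, and write
\[ \kappa(x) := \E[\Psi(0)\Psi(x)] \qquad \text{and} \qquad \N := \{ x \in \R^2 : \Psi(x) = 0 \} \]
for its \textit{correlation kernel} and its \textit{nodal set}. The components of $\N$ are the \textit{nodal lines}, and those of $\R^2 \setminus \N$ are the \textit{nodal domains}. We call $\kappa$ \textit{symmetric} if it is invariant under the symmetries of the square $[-1,1]^2$.

Since $\Psi$ and $-\Psi$ have the same law, the sign of $\Psi$ is a self-dual percolation model, and one expects it to behave critically. The usual quantitative form of this expectation is the following.

\begin{definition}[RSW estimate]
\label{def:rsw}
The \textbf{RSW estimate} holds for a random set $\mathcal{S} \subseteq \R^2$ if, whenever $D$ is a smooth bounded domain and $\gamma, \gamma'$ are disjoint arcs of $\partial D$ of positive length,
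\[ \liminf_{s \to \infty} \, \Pb\big( \text{some component of } \mathcal{S} \cap s\overline{D} \text{ meets both } s\gamma \text{ and } s\gamma' \big) > 0 . \]
\end{definition}

\subsection{Crossing estimates for planar Gaussian fields}

Beffara and Gayet \cite{BG17}, building on work of Tassion \cite{Tas16}, were the first to prove the RSW estimate for a nodal set. They treated smooth fields with a symmetric kernel satisfying
\begin{equation}
\label{eq:old}
\kappa \ge 0 \qquad \text{and} \qquad \kappa(x) = O(|x|^{-\alpha}) ,
\end{equation}
initially with $\alpha$ above roughly $325$. Beliaev and Muirhead \cite[Theorem 1.7]{BM18} reduced the requirement to $\alpha > 16$, and suggested that exponents down to $1$ might suffice. Rivera and Vanneuville \cite{RV19} then reached $\alpha > 4$, and Muirhead and Vanneuville \cite{MV20} reached $\alpha > 2$, with the decay imposed on a convolution square root of $\kappa$.

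For the set $\{\Psi > 0\}$, the theorem of K\"ohler-Schindler and Tassion \cite{KT23} removes the decay condition altogether. It does not give the estimate for $\N$, since a nodal crossing calls for a positive and a negative crossing at the same time, and these are negatively correlated.

All of these results rely on $\kappa \ge 0$, which by a theorem of Pitt \cite{Pitt82} is equivalent to the FKG inequality. So does Alexander's proof that nodal lines are bounded \cite{Alex96}. Much less is known without it. Muirhead, Rivera and Vanneuville \cite{MRV23} showed in great generality that the critical level is zero, and conjectured that the nodal lines are bounded; Muirhead \cite{Mui21} proved boundedness for additive fields $\Psi_1(x_1) + \Psi_2(x_2)$. Crossing estimates are known when negative correlations vanish asymptotically \cite{BMW21}, and for certain lattice models close to a product measure \cite{BGfkg}. The latter paper also describes a bound of Vanneuville for rectangle crossings of Gaussian fields, under decay conditions that depend on the shape of the rectangle.

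\subsection{Main results}

We remove the first condition in \eqref{eq:old}, apart from one degenerate case, and for power laws we remove all restrictions on the exponent. No smoothness or non-degeneracy of $\Psi$ is required.

\subsubsection{Conditions on the correlation kernel}

\begin{assumption}
\label{ass}
The kernel $\kappa$ is symmetric, and at least one of the following holds:
\begin{enumerate}
\item (Short range) $\kappa(x) = O(|x|^{-\alpha})$ for some $\alpha > 2$, and $\int_{\R^2} \kappa \neq 0$;
\item (Long range) For some $\alpha \in (0,2]$ and $c, C > 0$, we have $c|x|^{-\alpha} \le \kappa(x) \le C|x|^{-\alpha}$ for all sufficiently large $|x|$;
\item (Spectral condition) $\kappa(x) = \int e^{2\pi i \langle x, \xi\rangle} g(\xi)\, d\xi$ where, for some $\beta \in [0,2)$ and $c, C > 0$, we have $g(\xi) \le C |\xi|^{-\beta}(1+|\xi|)^{-3}$ everywhere and $g(\xi) \ge c|\xi|^{-\beta}$ near the origin.
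\end{enumerate}
\end{assumption}

In each case $\kappa$ may take negative values. If $\kappa \ge 0$ then $\int \kappa \neq 0$ automatically, so (1) includes \eqref{eq:old} for all $\alpha > 2$. It also includes, for instance, $(1 - a|x|^2)e^{-|x|^2/2}$ for $0 < a < 1/2$. Condition (2) includes the Cauchy kernels $(1+|x|^2)^{-\alpha/2}$. Condition (3) includes the band-limited field whose spectral measure is uniform on a disc. Its kernel $2J_1(|x|)/|x|$ changes sign infinitely often and is not integrable.

\subsubsection{Crossing estimates for the nodal set}

Write $\Lambda_r := [-r,r]^2$.

\begin{theorem}[RSW estimate for the nodal set]
\label{thm:main}
Under Assumption \ref{ass}, the RSW estimate holds for each of $\N$, $\{\Psi > 0\}$ and $\{\Psi < 0\}$.
\end{theorem}

\begin{theorem}[No percolation at criticality]
\label{thm:arm}
Under Assumption \ref{ass}, there are $c, C > 0$ such that, for all $R \ge r \ge 1$,
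\[ \Pb\big( \text{some component of } \{\Psi \ge 0\} \cap \Lambda_R \text{ meets both } \Lambda_r \text{ and } \partial\Lambda_R \big) \le C (r/R)^{c} . \]
Almost surely, all nodal lines and all nodal domains are bounded.
\end{theorem}

Theorem \ref{thm:arm} confirms the conjecture of \cite{MRV23} for these fields. To our knowledge, Theorem \ref{thm:main} is the first RSW estimate for the nodal set of a fixed field whose kernel changes sign, and the first for a field with non-integrable correlations.

\subsubsection{A weak FKG inequality}

For an even kernel $k$ and compactly supported finite signed measures $\mu, \nu$, set
\[ \langle \mu, \nu \rangle_k := \iint k(x-y) \, d\mu(x) \, d\nu(y) \qquad \text{and} \qquad \En_k(\mu) := \langle \mu, \mu \rangle_k . \]
We abbreviate $\En := \En_\kappa$, so that the \textit{energy} $\En(\mu)$ is the variance of $\int \Psi \, d\mu$. Let $\M$ denote the compactly supported finite \textit{positive} measures, and $\M(K)$ those supported in $K$.

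\begin{definition}
Let $p \ge 1$. The kernel $\kappa$ is \textbf{$p$-positive} if
\[ \En(\mu) + \En(\nu) \le p \, \En(\mu + \nu) \quad \text{for all } \mu, \nu \in \M . \]
\end{definition}

Thus $\kappa$ is $1$-positive exactly when $\kappa \ge 0$. For compact $K$, an \textit{increasing event on $K$} means an event $\{\Psi|_K \in A\}$, where $A \subseteq C(K)$ is open or closed and is preserved by adding non-negative functions. Decreasing events are defined likewise.

\begin{theorem}[Weak FKG inequality]
\label{thm:fkg}
Let $p \ge 1$. The inequality
\begin{equation}
\label{eq:fkg}
\Pb(A \cap B) \ge \big( \Pb(A) \, \Pb(B) \big)^p
\end{equation}
holds for all increasing events $A$ and $B$ if and only if $\kappa$ is $p$-positive.
\end{theorem}

For nodal domains nothing more is needed, and in particular no decay of correlations.

\begin{theorem}[RSW estimate for nodal domains]
\label{thm:dom}
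If $\kappa$ is symmetric and $p$-positive, then the RSW estimate holds for $\{\Psi > 0\}$. The lower bound is valid for all $s > 0$, and depends only on $p$, $D$, $\gamma$ and $\gamma'$.
\end{theorem}

\subsubsection{Limits of the results}

The analogue of Theorem \ref{thm:dom} for the nodal set is false, even for positively correlated mixing fields.

\begin{proposition}
\label{prop:counter}
There is a smooth field with an isotropic kernel $\kappa > 0$, tending to zero at infinity, whose nodal set does not satisfy the RSW estimate.
\end{proposition}

This example comes with no rate of decay. We do not determine the smallest $\alpha$ for which \eqref{eq:old} alone implies the RSW estimate for $\N$.

\begin{remark}
One would like to drop the condition $\int \kappa \ne 0$ in Assumption \ref{ass}, and to treat the random plane wave $\kappa(x) = J_0(|x|)$. We prove neither. By Theorem \ref{thm:fkg}, inequality \eqref{eq:fkg} fails in both cases for every $p$. Indeed, if $\kappa$ is integrable with $\int \kappa = 0$, choose $\xi$ with $\hat\kappa(\xi) > 0$. The two measures with densities $1 \pm \cos(2\pi \langle \xi, x \rangle)$ on $\Lambda_R$ have energy of order $R^2$, while their sum has energy $o(R^2)$. For the plane wave, the uniform measure on a circle whose radius is a zero of $J_0$ has zero energy, but it is the sum of two measures of positive energy.
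\end{remark}

\section{Overview of proofs and outline of paper}
\label{sec:overview}

Everything rests on one Gaussian inequality, Proposition \ref{prop:corr}, which converts bounds on the energy of positive measures into bounds on the probability of an intersection of monotone events. We use it in three ways:
\begin{enumerate}
\item Adding positive measures cannot cancel most of their energy. This gives \eqref{eq:fkg}, which lets us glue positive paths.
\item Subtracting positive measures with well-separated supports cannot cancel most of their energy. This lets us combine a positive path with a negative one, and takes the place of the quasi-independence estimates in earlier work.
\item Energy is subadditive, up to a constant, across a geometric sequence of annuli. This gives Theorem \ref{thm:arm}.
\end{enumerate}

Proposition \ref{prop:corr} is proved by the heat-flow argument familiar from Borell's reverse hypercontractivity and its multilinear forms \cite{Bor82, CDP15, Led14}. Those results concern arbitrary functions, and require an inequality between two quadratic forms. Our observation is that for monotone functions this inequality is only ever tested on positive measures, where it holds far more widely. Energies and Gaussian isoperimetry have been used for related purposes in \cite{MS22, Mui23}.

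The crossing argument follows the scheme of K\"ohler-Schindler and Tassion \cite{KT23}: find the last scale at which long crossings are likely, show that large paths reach down to that scale, and join them there. Their theorem assumes the FKG inequality, so we give a complete proof from \eqref{eq:fkg}, shortened by self-duality.

Section \ref{sec:gauss} contains the Gaussian estimates, Section \ref{sec:energy} the energy bounds, which are deterministic, and Section \ref{sec:cross} the crossing argument. These are assembled in Section \ref{sec:proofs}. Proposition \ref{prop:counter} is proved in Appendix \ref{app}.

Throughout, $c$ and $C$ are positive constants that may change from line to line, $B(r)$ is the closed ball of radius $r$ about the origin, and $|\mu|$ is the mass of $\mu \in \M$. `Positive-definite' is meant in the non-strict sense. A path is \textit{positive} if $\Psi > 0$ along it, and \textit{negative} if $\Psi < 0$ along it. We use two standard facts about a closed topological rectangle $Q$. First, every left-right path in $Q$ meets every top-bottom path. Second, if $F \subseteq Q$ is compact and no component of $F$ meets both the left and right sides, then $Q \setminus F$ contains a top-bottom path. We call the second fact \textit{duality}.

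\section{Gaussian estimates}
\label{sec:gauss}

\subsection{Correlation inequalities for monotone events}

\begin{proposition}
\label{prop:corr}
Let $p > 0$, let $K_1, \ldots, K_n$ be compact sets, and let $\epsilon_1, \ldots, \epsilon_n \in \{+1,-1\}$. Let $A_i$ be an event on $K_i$ that is increasing if $\epsilon_i = +1$ and decreasing if $\epsilon_i = -1$. For $\mu_i \in \M(K_i)$, put
\[ \Delta(\mu_1, \ldots, \mu_n) := p \, \En\Big( \sum_i \epsilon_i \mu_i \Big) - \sum_i \En(\mu_i) . \]
\begin{enumerate}
\item If $\Delta \ge 0$ for all such measures, then $\Pb(\bigcap_i A_i) \ge \prod_i \Pb(A_i)^p$.
\item If $\Delta \le 0$ for all such measures, then $\Pb(\bigcap_i A_i) \le \prod_i \Pb(A_i)^p$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove (1); for (2), reverse the inequality in \eqref{eq:fun} below.

Fix points $x_1, \ldots, x_N$, and let $X := (\Psi(x_j))_{j \le N}$. Let $F_1, \ldots, F_n$ be smooth bounded functions on $\R^N$, bounded below by a positive constant and with bounded derivatives of each order. Suppose that $\epsilon_i \partial_j F_i \ge 0$ for all $i, j$, and that $\partial_j F_i = 0$ unless $x_j \in K_i$. For $t \in [0,1]$ and $y \in \R^N$, define
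\[ u_i(t,y) := \E\big[ F_i(y + \sqrt{1-t} \, X) \big] \qquad \text{and} \qquad \mu_i(t,y) := \epsilon_i \sum_j \partial_j \log u_i(t,y) \, \delta_{x_j} . \]
The conditions on $\partial_j F_i$ pass to $\partial_j u_i$, so $\mu_i(t,y) \in \M(K_i)$.

Let $\mathcal{L} := \partial_t + \frac12 \sum_{j,l} \kappa(x_j - x_l) \partial_j \partial_l$. Gaussian integration by parts gives $\mathcal{L} u_i = 0$, and hence $\mathcal{L} \log u_i = -\frac12 \En(\mu_i)$. By the chain rule, $U := \prod_i u_i^p$ satisfies
\[ \mathcal{L} U = U \Big( -\frac{p}{2} \sum_i \En(\mu_i) + \frac{p^2}{2} \En\Big( \sum_i \epsilon_i \mu_i \Big) \Big) = \frac{p}{2} \, U \, \Delta(\mu_1, \ldots, \mu_n) . \]
Another integration by parts shows that the derivative of $t \mapsto \E[U(t, \sqrt{t} X)]$ is $\E[(\mathcal{L}U)(t, \sqrt{t} X)]$, which is non-negative. Comparing $t = 1$ with $t = 0$,
\begin{equation}
\label{eq:fun}
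\E\Big[ \prod_i F_i^p \Big] \ge \prod_i \E[F_i]^p .
\end{equation}

Next let $G_i : C(K_i) \to [0,1]$ be Lipschitz, and monotone in the direction $\epsilon_i$. Take a finite $\eta$-net in $K_i$, and a continuous partition of unity $(\phi_x)$ on $K_i$ indexed by the net, with $\phi_x$ supported within distance $2\eta$ of $x$. The map $\Pi f := \sum_x f(x) \phi_x$ preserves order, and $\Pi f \to f$ uniformly as $\eta \to 0$. Thus $G_i \circ \Pi$ is a monotone Lipschitz function of finitely many values of $\Psi$ in $K_i$. Mollifying it and adding a small constant produces a function $F_i$ as above. By bounded convergence, \eqref{eq:fun} holds for the $G_i$.

Finally, identify $A_i$ with a subset of $C(K_i)$. If it is open take $G_i := \min\{1, m \operatorname{dist}(\cdot, A_i^c)\}$, and if it is closed take $G_i := \max\{0, 1 - m \operatorname{dist}(\cdot, A_i)\}$. These functions are Lipschitz, are monotone in the direction $\epsilon_i$, and converge pointwise to $\id_{A_i}$ as $m \to \infty$.
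\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fkg}]
Sufficiency is part (1) of Proposition \ref{prop:corr} with $n = 2$ and $\epsilon_1 = \epsilon_2 = +1$.

For necessity, let $\mu, \nu \in \M$ and put $a := \En(\mu)$, $b := \En(\nu)$ and $v := \En(\mu + \nu)$. If $ab = 0$ then $v = a + b$ and there is nothing to prove. Otherwise, consider the increasing events $A := \{\int \Psi \, d\mu > ta\}$ and $B := \{\int \Psi \, d\nu > tb\}$. As $t \to \infty$ we have $\log (\Pb(A)\Pb(B)) \sim -t^2(a+b)/2$. On the other hand,
\[ \Pb(A \cap B) \le \Pb\Big( \int \Psi \, d(\mu + \nu) > t(a+b) \Big) \le \exp\Big( - \frac{t^2 (a+b)^2}{2v} \Big) , \]
where the right side is read as zero if $v = 0$. So \eqref{eq:fkg} forces $a + b \le pv$.
\end{proof}

\subsection{Crossings of squares}

For smooth non-degenerate fields the next lemma is standard. We give a proof since $\Psi$ is only assumed continuous.

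\begin{lemma}
\label{lem:square}
Suppose that $\kappa$ is symmetric and $p$-positive. Then each axis-parallel square $Q$ contains a positive left-right path with probability at least $1/2$.
\end{lemma}

\begin{proof}
Let $T := \sup_\pi \min_{x \in \pi} \Psi(x)$, where $\pi$ ranges over left-right paths in $Q$. We must show that $\Pb(T > 0) \ge 1/2$.

By weak compactness, some probability measure $\mu$ on $Q$ minimises $\En$. Let $\mu'$ be the restriction of $\mu$ to a ball of positive mass, so small that $\kappa(x-y) \ge 1/2$ for all $x, y$ in it. Then $p \, \En(\mu) \ge \En(\mu') > 0$. Differentiating $\En((1-t)\mu + t\delta_x)$ at $t = 0$ shows that $\kappa * \mu \ge \En(\mu) > 0$ on $Q$. By Gaussian regression,
\[ \Psi = Z \, \frac{\kappa * \mu}{\En(\mu)} + \Psi' , \qquad Z := \int \Psi \, d\mu , \]
with $\Psi'$ independent of $Z$. Given $\Psi'$, the variable $T$ is a strictly increasing function of $Z$. Hence $\Pb(T = 0) = 0$.

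If $T < 0$, no component of $\{\Psi \ge 0\} \cap Q$ meets both the left and right sides, since a small neighbourhood of it would contain a left-right path on which $\Psi > T/2$. By duality there is then a negative top-bottom path. Rotating and changing sign gives $\Pb(T < 0) \le \Pb(T > 0)$.
\end{proof}

\section{Energy estimates}
\label{sec:energy}

In this section $\kappa$ satisfies Assumption \ref{ass}. For $\alpha > 0$ we write $w(x) := (1+|x|)^{-\alpha}$.

\subsection{Comparison with a positive kernel}

Say that a continuous even positive-definite function $k$ has \textit{type $\alpha$} if $|k| \le Cw$ and, in addition,
\[ \int k > 0 \ \text{ if } \alpha > 2 , \qquad \liminf_{|x| \to \infty} |x|^\alpha k(x) > 0 \ \text{ if } \alpha \le 2 . \]

We shall need an even Schwartz function $\psi \ge 0$ with $\psi(0) > 0$, whose Fourier transform is non-negative and supported in a prescribed ball about the origin. To obtain one, take $\hat\psi = \chi * \chi$ for an even bump function $\chi \ge 0$ with small support.

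\begin{lemma}
\label{lem:reduce}
There are $\alpha > 0$ and kernels $k_-, k_+$ of type $\alpha$ such that $\En_{k_-} \le \En \le \En_{k_+}$ on all compactly supported signed measures.
\end{lemma}

\begin{proof}
In cases (1) and (2) of Assumption \ref{ass}, take $k_\pm := \kappa$. In case (3) it is enough to arrange $\hat k_- \le g \le \hat k_+$. Recall that the Fourier transform of $e^{-|x|}$ is comparable to $(1+|\xi|)^{-3}$, and that for $\beta \in (0,2)$ the Fourier transform of $|x|^{\beta - 2}$ is a positive multiple of $|\xi|^{-\beta}$. If $\beta = 0$, take $\alpha := 3$, $k_- := c\psi$ and $k_+ := Ce^{-|\cdot|}$. If $\beta > 0$, take $\alpha := 2 - \beta$, and convolve each of these two functions with $|\cdot|^{-\alpha}$; both convolutions are comparable to $w$.
\end{proof}

We fix $\alpha$ and $k := k_-$ for the rest of the section.

\begin{proposition}[Energy of positive measures]
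\label{prop:comp}
For all $\mu \in \M$,
\begin{equation}
\label{eq:comp}
c \, \En_w(\mu) \le \En_k(\mu) \le \En(\mu) \le C \, \En_w(\mu) .
\end{equation}
Consequently $\kappa$ is $p$-positive for some $p \ge 1$.
\end{proposition}

\begin{proof}
The second claim follows from the first, since $w \ge 0$ gives $\En_w(\mu) + \En_w(\nu) \le \En_w(\mu + \nu)$ on $\M$. By Lemma \ref{lem:reduce}, only the first inequality in \eqref{eq:comp} needs proof.

Suppose that $\alpha > 2$. Then $\hat k$ is continuous and non-negative with $\hat k(0) > 0$, so $\hat k \ge c \hat\psi$ for a suitable $\psi$. Partition the plane into a grid of squares $(Q_z)_{z \in \mathbb{Z}^2}$, so small that $\psi \ge \psi(0)/2$ on $Q_z - Q_z$. As $\psi \ge 0$,
\[ \En_k(\mu) \ge c \, \En_\psi(\mu) \ge c \sum_z \mu(Q_z)^2 . \]
Since $w$ is summable over $\mathbb{Z}^2$, Young's inequality gives
\[ \En_w(\mu) \le C \sum_{z,z'} w(z - z') \mu(Q_z)\mu(Q_{z'}) \le C \sum_z \mu(Q_z)^2 . \]

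Suppose that $\alpha \le 2$. There are constants such that $k \ge c_0 w - C_0 \id_{B(L)}$. With $\phi := \id_{B(M)}$, this gives
\[ k * \phi \ge c_0 \, w * \phi - C_0 \pi L^2 \, \id_{B(M+L)} . \]
The function $w * \phi$ is radially non-increasing. Its minimum over $B(M+L)$ is therefore the integral of $w$ over the ball of radius $M$ centred at $(M+L, 0)$. As $M \to \infty$ this increases to $\int_{\{x_1 > L\}} w = \infty$. We may thus fix $M$ so that $k * \phi \ge \frac{c_0}{2} \, w * \phi \ge c w$. Writing $\mu_z$ for the translate of $\mu$ by $z$, the Cauchy-Schwarz inequality for $\langle \cdot, \cdot \rangle_k$ yields
\[ c \, \En_w(\mu) \le \En_{k * \phi}(\mu) = \int_{B(M)} \langle \mu, \mu_z \rangle_k \, dz \le \pi M^2 \, \En_k(\mu) . \qedhere \]
\end{proof}

\subsection{Measures on separated sets}

\begin{proposition}
\label{prop:sep}
Let $K, K'$ be disjoint compact sets. There is a $q \ge 1$ such that, for all sufficiently large $s$, all $\mu \in \M(sK)$ and all $\nu \in \M(sK')$,
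\[ \En(\mu) + \En(\nu) \le q \, \En(\mu - \nu) . \]
\end{proposition}

When $\alpha < 2$ the cross term $\langle \mu, \nu \rangle_\kappa$ is not negligible, and we argue by compactness. In that case fix $c_1, C_1 > 0$ such that $|k(x)| \le C_1|x|^{-\alpha}$ for all $x \ne 0$ and $k(x) \ge c_1 |x|^{-\alpha}$ for large $|x|$. Let $\mathcal{K}$ be the set of even functions $f$ that are positive-definite as distributions and satisfy
\[ c_1 |x|^{-\alpha} \le f(x) \le C_1 |x|^{-\alpha} \quad \text{almost everywhere.} \]
For $f \in \mathcal{K} \cup \{k\}$, put $f^{(t)}(x) := t^\alpha f(tx)$. The functions $|x|^\alpha f^{(t)}$ are bounded in $L^\infty$, and $|x|^{-\alpha}$ is locally integrable. By weak-$*$ compactness, each sequence $t_j \to \infty$ has a subsequence along which, for some $f_\infty \in \mathcal{K}$,
\begin{equation}
\label{eq:blow}
\int f^{(t_j)} \varphi_j \to \int f_\infty \varphi
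\end{equation}
whenever the $\varphi_j$ are continuous, have a common compact support, and converge uniformly to $\varphi$. For a compactly supported signed measure $\sigma$ and $\varphi \in C_c^\infty(\R^2)$, write $\varphi_\sigma(z) := \int \varphi(z + x) \, d\sigma(x)$.

\begin{lemma}
\label{lem:unique}
Let $\alpha < 2$ and $f \in \mathcal{K}$. If $\int f \varphi_\sigma = 0$ for all $\varphi \in C_c^\infty(\R^2)$, then $\sigma = 0$.
\end{lemma}

\begin{proof}
Suppose that $\sigma \neq 0$. By Weierstrass's theorem there is a least $N \ge 0$ such that the homogeneous polynomial $P(\xi) := \frac{1}{N!} \int \langle x, \xi \rangle^N d\sigma(x)$ is not identically zero. Applying the hypothesis to $\varphi(\cdot/t)$ and changing variables,
\[ \int f^{(t)}(z) \Big( t^N \int \varphi(z + x/t) \, d\sigma(x) \Big) dz = 0 . \]
By Taylor's theorem the bracket converges uniformly to $P(\partial)\varphi(z)$ as $t \to \infty$. So \eqref{eq:blow} provides $f_\infty \in \mathcal{K}$ with $P(\partial) f_\infty = 0$ as a distribution.

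Let $F := f_\infty * \chi * \chi$ for a non-zero even bump function $\chi \ge 0$. Then $F$ is continuous and positive-definite, $F(0) > 0$, $F$ tends to zero at infinity, and $P(\partial) F = 0$. By Bochner's theorem, $F$ is the Fourier transform of a non-zero finite positive measure $\rho$, and $\rho$ is carried by $\{P = 0\}$. This set lies in finitely many lines through the origin, so $\rho(e^\perp) > 0$ for some unit vector $e$. But then
\[ \frac{1}{2T} \int_{-T}^T F(te) \, dt \to \rho(e^\perp) > 0 \quad \text{as } T \to \infty , \]
which contradicts the decay of $F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sep}]
By \eqref{eq:comp} and Lemma \ref{lem:reduce}, it suffices to prove the statement with $\En_k$ in place of $\En$. Since $\operatorname{dist}(sK, sK') \ge cs$,
\begin{equation}
\label{eq:crossterm}
\En_k(\mu) + \En_k(\nu) = \En_k(\mu - \nu) + 2\langle \mu, \nu \rangle_k \le \En_k(\mu - \nu) + C s^{-\alpha} |\mu| |\nu| .
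\end{equation}

Suppose that $\alpha \ge 2$. For $1 \le 2^j \le s$, split $sK$ into at most $C s^2 4^{-j}$ sets of diameter at most $2^j$. By Cauchy-Schwarz, $\mu \otimes \mu$ gives mass at least $c 4^j s^{-2} |\mu|^2$ to $\{|x - y| \le 2^j\}$. As $w \ge c \sum_{j \ge 0} 2^{-\alpha j} \id_{B(2^j)}$, it follows from \eqref{eq:comp} that
\[ \En_k(\mu) \ge c \, |\mu|^2 s^{-2} \sum_{1 \le 2^j \le s} 2^{(2-\alpha)j} \ge c \, |\mu|^2 s^{-\alpha} \log s , \]
and likewise for $\nu$. For large $s$, the last term in \eqref{eq:crossterm} is therefore at most half of the left side, as required.

Suppose that $\alpha < 2$. By \eqref{eq:crossterm} it is enough to show that $\En_k(\mu - \nu) \ge c s^{-\alpha} (|\mu| + |\nu|)^2$ for all large $s$. If this fails, then after rescaling we find $s_j \to \infty$, $\mu_j \in \M(K)$ and $\nu_j \in \M(K')$ such that
\[ |\mu_j| + |\nu_j| = 1 \qquad \text{and} \qquad \En_{k^{(s_j)}}(\sigma_j) \to 0 , \quad \text{where } \sigma_j := \mu_j - \nu_j . \]
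Pass to a subsequence along which $\mu_j$ and $\nu_j$ converge weakly, and $k^{(s_j)}$ converges to some $f \in \mathcal{K}$ in the sense of \eqref{eq:blow}. The limit $\sigma$ of $\sigma_j$ is non-zero because $K$ and $K'$ are disjoint. For $\varphi \in C_c^\infty(\R^2)$, the energies $\En_{k^{(s_j)}}(\varphi \, dx)$ are bounded, so by Cauchy-Schwarz
\[ \int k^{(s_j)} \varphi_{\sigma_j} = \langle \sigma_j, \varphi \, dx \rangle_{k^{(s_j)}} \to 0 . \]
Since $\varphi_{\sigma_j} \to \varphi_\sigma$ uniformly, we get $\int f \varphi_\sigma = 0$. This contradicts Lemma \ref{lem:unique}.
\end{proof}

\subsection{Measures on nested annuli}

\begin{proposition}
\label{prop:ann}
Let $r \ge 1$, $r_i := 4^i r$ and $\mathcal{A}_i := \Lambda_{3r_i} \setminus \operatorname{int} \Lambda_{r_i}$. There is a constant $C_2$, depending only on $\kappa$, such that for all $n$ and all $\mu_i \in \M(\mathcal{A}_i)$,
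\[ \En\Big( \sum_{i=0}^n \mu_i \Big) \le C_2 \sum_{i=0}^n \En(\mu_i) . \]
\end{proposition}

\begin{proof}
By \eqref{eq:comp} we may work with $\En_w$. The diameter of $\mathcal{A}_i$ is at most $Cr_i$, so $\En_w(\mu_i) \ge c r_i^{-\alpha} |\mu_i|^2$. For $i < j$ we have $\operatorname{dist}(\mathcal{A}_i, \mathcal{A}_j) \ge r_j/4$, and hence
\[ \langle \mu_i, \mu_j \rangle_w \le C r_j^{-\alpha} |\mu_i| |\mu_j| \le C \, 2^{-\alpha(j-i)} \big( \En_w(\mu_i) + \En_w(\mu_j) \big) . \]
Summing over $i < j$ gives the result.
\end{proof}

\section{Crossing arguments}
\label{sec:cross}

In this section we assume only that $\kappa$ is symmetric and $p$-positive, and constants do not depend on $\kappa$ except through $p$. The existence of a positive path within a given family of paths in a compact set is an open increasing event. Iterating \eqref{eq:fkg}, any $n$ such events satisfy
\begin{equation}
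\label{eq:many}
\Pb(A_1 \cap \dots \cap A_n) \ge \big( \Pb(A_1) \cdots \Pb(A_n) \big)^{p^{n-1}} .
\end{equation}
Let $H(a,b)$ be the probability that $[0,a] \times [0,b]$ contains a positive left-right path. It is non-increasing in $a$ and non-decreasing in $b$, and Lemma \ref{lem:square} gives $H(a,b) \ge 1/2$ for $a \le b$. Our goal is to bound from below
\[ h(r) := H(6r, 2r) . \]

\subsection{Gluing constructions}

\begin{lemma}
\label{lem:glue}
For $\lambda, M > 1$ there is a $C = C(p, \lambda, M)$ such that $H(Mb, b) \ge H(\lambda b, b)^C$ for all $b > 0$.
\end{lemma}

\begin{proof}
Cover $[0, Mb] \times [0,b]$ by translates of $[0, \lambda b] \times [0,b]$, with consecutive ones overlapping in a square. Require a positive horizontal crossing of each translate, and a positive vertical crossing of each overlap. Each of these events has probability at least $H(\lambda b, b)$. Now apply \eqref{eq:many}.
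\end{proof}

For $0 < 3t < a$, let $G(a,b,t)$ be the event that $[-a,a] \times [0,b]$ contains a positive path from $[-t,t] \times \{0\}$ to its left side.

\begin{lemma}
\label{lem:mirror}
We have $H(2(a-t), b) \ge \Pb(G(a,b,t))^{2p}$.
\end{lemma}

\begin{proof}
Put $v := a - t$. The translate of $G(a,b,t)$ by $(t,0)$ provides a positive path from $[0,2t] \times \{0\}$ to the line $x_1 = -v$. Its mirror image provides one from $[-2t,0] \times \{0\}$ to the line $x_1 = v$. Suppose that both events occur. If either path leaves $[-v,v] \times [0,b]$, then it crosses this rectangle from left to right. If neither does, their endpoints alternate around the boundary, so the paths meet and their union crosses the rectangle. Now apply \eqref{eq:fkg}.
\end{proof}

We use two instances of this event,
\[ G_1(r) := G\big(\tfrac54 r, \, 2r, \, \tfrac18 r\big) \qquad \text{and} \qquad G_2(r) := G\big(r, \, \tfrac74 r, \, \tfrac1{16} r\big) . \]
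The rectangles in Lemma \ref{lem:mirror} then have aspect ratios $9/8$ and $15/14$, and heights $2r$ and $\frac74 r$. By Lemmas \ref{lem:glue} and \ref{lem:mirror}, there is a $\theta = \theta(p) > 0$ such that
\begin{equation}
\label{eq:G}
\Pb(G_1(r)) \le h(r)^\theta \quad \text{and} \quad \Pb(G_2(r)) \le h(r)^\theta \qquad \text{for all } r > 0 .
\end{equation}

Finally, the annulus $\Lambda_{3r} \setminus \operatorname{int} \Lambda_r$ is the union of four $6r \times 2r$ rectangles. Let $\mathrm{Circ}(r)$ be the event that each of them is crossed lengthwise by a positive path. The union of these four paths is connected, and it meets every connected set that meets both $\Lambda_r$ and $\partial \Lambda_{3r}$. By \eqref{eq:many},
\begin{equation}
\label{eq:circ}
\Pb(\mathrm{Circ}(r)) \ge h(r)^C .
\end{equation}

\subsection{Crossings of long rectangles}

\begin{proposition}
\label{prop:long}
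There is a $c = c(p) > 0$ such that $h(n) \ge c$ for all $n > 0$.
\end{proposition}

\begin{proof}
Fix $\eta = \eta(p) \in (0, 1/4)$ so small that
\begin{equation}
\label{eq:eta}
2 \eta^\theta \le 60^{-p(2p+1)} .
\end{equation}
By continuity of $\Psi$ we have $\liminf_{r \to 0} h(r) \ge \Pb(\Psi(0) > 0) = 1/2$. So there is a largest $m$ among $n, n/2, n/4, \ldots$ with $h(m) \ge \eta$. If $m \ge n/2$, then $h(n) \ge H(12m, 2m) \ge \eta^C$ by Lemma \ref{lem:glue}. We may therefore assume that $4m \le n$, and we have
\[ h(r) < \eta \quad \text{for } r = 2m, 4m, \ldots, n . \]

Let $S_r := [-\frac54 r, \frac54 r] \times [-r,r]$. Let $L(r)$ be the event that $S_r$ contains a positive path from $\Lambda_m$ to its left side, and $L'(r)$ the same event for the right side. We prove by induction that
\begin{equation}
\label{eq:ind}
\Pb(L(r)) \ge 1/60 \quad \text{for } r = 2m, 4m, \ldots, n .
\end{equation}
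The event $L(2m)$ is implied by a left-right crossing of $[-\frac52 m, -m] \times [-m,m]$, so it has probability at least $1/2$. Now assume \eqref{eq:ind} for some $r \le n/2$.

\smallskip
\textit{Step 1: paths at scale $r$ are unlikely to avoid $\Lambda_m$.} Let $I := [-\frac18 r, \frac18 r] \times \{-r\}$. Let $X$ be the event that $S_r \setminus \Lambda_m$ contains a positive path from $I$ to the top, left or right side of $S_r$. This is an increasing event.

On $X \cap L(r) \cap L'(r)$, the segment $I$ is joined to the left or right side of $S_r$ by a positive path in $S_r$. This is clear unless the path $\pi$ given by $X$ ends on the top side. In that case, join the paths given by $L(r)$ and $L'(r)$ by a segment in $\Lambda_m$ to form a left-right crossing of $S_r$. This crossing meets $\pi$, and it does so outside $\Lambda_m$. Hence $\pi$ meets one of the two positive paths, which proves the claim.

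Thus a translate of $G_1(r)$, or its mirror image, occurs. Using \eqref{eq:fkg} twice, and then \eqref{eq:G},
\[ \big( \Pb(X) \, 60^{-2p} \big)^p \le \Pb\big( X \cap L(r) \cap L'(r) \big) \le 2\eta^\theta . \]
By \eqref{eq:eta}, $\Pb(X) \le 1/60$.

\smallskip
\textit{Step 2: a path at scale $2r$.} Let $J := \{r\} \times [-\frac18 r, \frac18 r]$ and $W := [-\frac52 r, r] \times [-2r, 2r]$. Let $Y$ be the event that $W$ contains a positive path from $J$ to its left side.

The right side of the square $[-\frac52 r, r] \times [0, \frac72 r]$ is the union of $14$ vertical translates of $J$. We apply Lemma \ref{lem:square}, the union bound and stationarity. With probability at least $1/28$, the strip $[-\frac52 r, r] \times \R$ contains a positive path from $J$ to the line $x_1 = -\frac52 r$. If this path stays in $W$, then $Y$ occurs. Otherwise it joins $J$ to the top or bottom of $W$ inside $W$, and each of these two events is a congruent copy of $G_2(2r)$. By \eqref{eq:G} and \eqref{eq:eta},
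\[ \Pb(Y) \ge \tfrac{1}{28} - 2\eta^\theta \ge \tfrac{1}{30} . \]

\smallskip
\textit{Step 3: the path at scale $2r$ visits $\Lambda_m$.} The rotation by $\pi/2$ about the origin preserves $\Lambda_m$, maps $I$ to $J$, and maps $S_r$ to $S_r^\perp := [-r,r] \times [-\frac54 r, \frac54 r]$. Let $X^\perp$ be the corresponding rotation of $X$.

A path that realises $Y$ stays in $\{x_1 \le r\}$ and ends outside $S_r^\perp$. So an initial part of it lies in $S_r^\perp$ and joins $J$ to one of the other three sides. Unless $X^\perp$ occurs, this part meets $\Lambda_m$. Since $W \subseteq S_{2r}$ and the two rectangles have the same left side, $Y \setminus X^\perp \subseteq L(2r)$. Hence
\[ \Pb(L(2r)) \ge \tfrac1{30} - \tfrac1{60} = \tfrac1{60} , \]
which completes the proof of \eqref{eq:ind}.

\smallskip
To conclude, note that $\Lambda_{3m} \subseteq S_n$. On $L(n) \cap L'(n) \cap \mathrm{Circ}(m)$, the rectangle $S_n$ therefore contains a positive left-right path. By \eqref{eq:fkg}, \eqref{eq:circ}, \eqref{eq:ind} and the bound $h(m) \ge \eta$, we get $H(\frac52 n, 2n) \ge c(p)$. Lemma \ref{lem:glue} finishes the proof.
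\end{proof}

A \textit{chain} is a finite sequence of closed squares from an axis-parallel grid in which consecutive squares share a side. We identify a chain with the union of its squares.

\begin{corollary}
\label{cor:chain}
Let $K$ be a chain of $N$ squares. For every $s > 0$, with probability at least $c(p,N) > 0$, the chain $sK$ contains a positive path from its first square to its last.
\end{corollary}

\begin{proof}
Require each square to be crossed in both directions, and each union of two consecutive squares to be crossed lengthwise. The union of these crossings is connected. Now apply Proposition \ref{prop:long} and \eqref{eq:many}.
\end{proof}

\section{Proof of the main results}
\label{sec:proofs}

Fix $D$, $\gamma$ and $\gamma'$ as in Definition \ref{def:rsw}. Take a smooth simple arc through $D$ from an interior point of $\gamma$ to an interior point of $\gamma'$, transversal to $\partial D$, and prolong it slightly at both ends. Thickening this arc gives an embedding $\Phi : [-2,2]^2 \to \R^2$ such that the topological rectangle $Q := \Phi([-1,1] \times [-2,2])$ lies in $\overline{D}$, with its left side in $\gamma$ and its right side in $\gamma'$. In a sufficiently fine grid, choose chains
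\[ K_+ \subseteq \Phi\big( (-2,2) \times (0,2) \big) \qquad \text{and} \qquad K_- \subseteq \Phi\big( (-2,2) \times (-2,0) \big) , \]
each with its first square in $\Phi(\{x_1 < -1\})$ and its last square in $\Phi(\{x_1 > 1\})$. These chains are disjoint, and a path in either one from its first square to its last contains a left-right crossing of $Q$.

Let $A_s$ be the event that $sK_+$ contains such a path that is positive, and $B_s$ the event that $sK_-$ contains such a path that is negative.

\subsubsection*{Proof of Theorem \ref{thm:dom}}
Corollary \ref{cor:chain} bounds $\Pb(A_s)$ from below, for all $s > 0$, by a constant depending only on $p$ and $K_+$. On $A_s$ there is a positive path in $s\overline{D}$ from $s\gamma$ to $s\gamma'$. \qed

\subsubsection*{Proof of Theorem \ref{thm:main}}
By Proposition \ref{prop:comp}, $\kappa$ is $p$-positive for some $p$. Theorem \ref{thm:dom} and the symmetry $\Psi \mapsto -\Psi$ give the claim for $\{\Psi > 0\}$ and $\{\Psi < 0\}$, and show that $\Pb(A_s)$ and $\Pb(B_s)$ are bounded below.

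The event $A_s$ is increasing on $sK_+$, and $B_s$ is decreasing on $sK_-$. By Proposition \ref{prop:sep}, part (1) of Proposition \ref{prop:corr} applies with $(\epsilon_1, \epsilon_2) = (+1,-1)$ and exponent $q$. So for all large $s$,
\[ \Pb(A_s \cap B_s) \ge \big( \Pb(A_s) \, \Pb(B_s) \big)^q \ge c . \]
On $A_s \cap B_s$, every top-bottom path in $sQ$ meets both a positive and a negative path, and hence meets $\N$. By duality, some component of $\N \cap sQ$ meets the left and right sides of $sQ$. These lie in $s\gamma$ and $s\gamma'$. \qed

\subsubsection*{Proof of Theorem \ref{thm:arm}}
Let $r_i$, $\mathcal{A}_i$ and $C_2$ be as in Proposition \ref{prop:ann}. Let $E_i$ be the event that $\mathrm{Circ}(r_i)$ fails for the field $-\Psi$. This is a closed increasing event on $\mathcal{A}_i$. By Propositions \ref{prop:comp} and \ref{prop:long} and by \eqref{eq:circ}, we have $\Pb(E_i) \le 1 - c$. By Proposition \ref{prop:ann}, part (2) of Proposition \ref{prop:corr} applies with exponent $1/C_2$, so that
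\[ \Pb(E_0 \cap \dots \cap E_{n-1}) \le (1-c)^{n/C_2} . \]
If a connected subset of $\{\Psi \ge 0\}$ meets both $\Lambda_r$ and $\partial \Lambda_R$, then $E_i$ occurs for every $i$ with $3r_i \le R$. There are at least $\log_4(R/3r)$ such indices, which gives the stated bound.

Letting $n \to \infty$, and then letting $r$ range over the positive integers, we see that almost surely $\{\Psi \ge 0\}$ has no unbounded component. By symmetry the same holds for $\{\Psi \le 0\}$. Every nodal line and every nodal domain is a connected subset of one of these two sets. \qed

\appendix

\section{A positively correlated counterexample}
\label{app}

We prove Proposition \ref{prop:counter}, using the following special case of \cite[Corollary 1.10]{MRV23} (numbered as in the arXiv version). Let $F$ be a smooth, centred, stationary and isotropic planar Gaussian field whose covariance decays exponentially and whose spectral measure has full support. Then, for all $\ell, \varepsilon > 0$, the probability that $\{F \ge \ell\} \cap B(R)$ has a component of diameter greater than $\varepsilon R$ tends to zero as $R \to \infty$. By symmetry, the same is true of $\{|F| \ge \ell\}$.

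Let $\Psi_1, \Psi_2, \ldots$ be independent fields with kernel $e^{-|x|^2/2}$, and let $a_j := 2^{-j^2}$. For scales $1 = L_1 \le L_2 \le \cdots$ to be chosen, set
\[ \Psi := \sum_{i \ge 1} a_i \Psi_i(\cdot / L_i) \qquad \text{and} \qquad F_j := \sum_{i < j} a_i \Psi_i(\cdot / L_i) . \]
The field $\Psi$ is smooth, and its covariance $\sum_i a_i^2 e^{-|x|^2/(2L_i^2)}$ is isotropic, positive and tends to zero. Normalising the variance does not change $\N$.

Suppose that $L_1, \ldots, L_{j-1}$ have been chosen. By the result quoted above, there is an $s_j \ge j$ such that, with probability at least $1 - 1/j$, every component of $\{|F_j| \ge a_j / j\} \cap B(s_j)$ has diameter at most $s_j/10$. Put $L_j := \max\{L_{j-1}, j s_j\}$.

Since $s_j / L_i \le 1/j$ for $i \ge j$, and $\sum_{i > j} a_i = o(a_j)$, we have
\[ \sup_{B(s_j)} \big| a_j^{-1} (\Psi - F_j) - \Psi_j(0) \big| \to 0 \quad \text{in probability.} \]
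As $\Psi_j(0)$ is standard Gaussian, with probability tending to one $|\Psi - F_j| \ge a_j / j$ throughout $B(s_j)$. On this event $\N \cap B(s_j) \subseteq \{|F_j| \ge a_j/j\}$. Hence, with probability tending to one, all components of $\N \cap B(s_j)$ have diameter at most $s_j/10$. The RSW estimate therefore fails for the unit disc and any two boundary arcs at distance greater than $1/10$. \qed

\end{document}
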